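\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rig}{rig}
\DeclareMathOperator{\comp}{comp}
\DeclareMathOperator{\dof}{dof}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\im}{im}

\title{An asymptotic characterisation of graph rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

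\begin{document}
\maketitle

\begin{abstract}
We show that one Hall-type condition governs the generic rigidity of all graphs in high dimension.
It asks that whenever $s$ new coordinates are appended to a generic configuration in $\RR^d$,
the ranks of the neighbourhoods exceed $d$ by at least $ds$ in total.
Vertex connectivity and Maxwell's edge count arise from the two extreme values of $s$.
For every $n$-vertex graph, the largest dimension $\ell$ in which the condition holds
and the largest dimension in which the graph is rigid
differ by $O(\sqrt{\ell}\log^{3/2}n+\sqrt n)$.
The term $\sqrt n$ cannot be removed.
We also prove a min--max formula for the rank of the $d$-dimensional rigidity matrix of an arbitrary graph,
with error $O(n\sqrt d)$.

As consequences, the largest dimension in which a graph is rigid
can be computed in deterministic polynomial time up to an additive error of $O(\sqrt n\log^{3/2}n)$,
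and for dense graphs it is determined asymptotically by the minimum degree and the limit graphon.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph on $n\ge2$ vertices.
A configuration $p:V\to\RR^d$ is \defn{generic} if its coordinates are algebraically independent over $\mathbb{Q}$.
The \defn{rigidity matrix} of $(G,p)$ is the matrix of the linear system
\[
  \ip{p_u-p_v}{m_u-m_v}=0\qquad(uv\in E)
\]
in the unknown velocities $m:V\to\RR^d$.
Its rank is the same for all generic $p$, and we denote it by $r_d(G)$.
For $n>d$ we have $r_d(G)\le dn-\binom{d+1}2$, and $G$ is \defn{$d$-rigid} if equality holds.
By a theorem of Asimow and Roth~\cite{AR78}, this happens exactly when every continuous motion of a generic configuration
that keeps the edge lengths keeps all distances.
We write $\rig(G)$ for the largest $d<n$ such that $G$ is $d$-rigid.
(Here and below, the maximum of an empty set is $0$.)

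Rigidity on the line is connectivity, and rigidity in the plane is characterised by edge counts~\cite{PG27,Lam70}.
For general $d$ no efficiently checkable characterisation is known, and recent work has concentrated on sufficient conditions.
Vill\'anyi~\cite{Vil} proved that $d(d+1)$-connected graphs are $d$-rigid.
Krivelevich, Lew and Michaeli~\cite{KLM} conjectured that any minimum degree which forces both $d$-connectivity
and the presence of $dn-\binom{d+1}2$ edges also forces $d$-rigidity.
They proved this for $d=O(\sqrt n)$, and singled out linear $d$ as the difficult range.
Jord\'an, Liu and Vill\'anyi~\cite{JLV} extended the result to $d\le n/29$,
and Haslegrave, Michaeli and Nixon~\cite{HMN} treated complements of bounded-degree graphs.
For random and pseudorandom graphs see~\cite{PP,Pel,KLM26a,KLM26b}.

These results concern particular classes of graphs.
Behind them lies a general question:
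what, besides a small separator or a shortage of edges, can prevent a graph from being rigid in high dimension?
In this paper we answer it up to lower-order terms.

Let $1\le d\le n$ and fix a generic $p:V\to\RR^d$.
A \defn{lift} of $p$ is a map $q:V\to\RR^{d+s}$, where $s\ge0$,
whose first $d$ coordinates are $p$ and whose image spans $\RR^{d+s}$.
The new coordinates need not be generic.
For $U\subseteq V$, let $\rk_q(U)$ be the dimension of the linear span of $q(U)$.
We say that $G$ satisfies the \defn{lifting condition} in dimension $d$ if every lift obeys
\begin{equation}\label{eq:lift}
  \sum_{v\in V}\bigl(\rk_q(N(v))-d\bigr)\ \ge\ ds .
\end{equation}
This does not depend on the choice of $p$ (see Section~\ref{sec:generic}).
Let $\ell(G)$ be the largest $d$ for which the lifting condition holds.

The familiar obstructions to rigidity correspond to particular lifts.
\begin{itemize}
\item For $s=0$, inequality~\eqref{eq:lift} says that $\delta(G)\ge d$. Assume this below.
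\item For $s=n-d$ it says that $|E|\ge dn-d^2/2$, which is Maxwell's count up to an additive $d/2$.
\item Suppose that a set $S$ of fewer than $d$ vertices separates $G$,
and let $\lambda\ne0$ be a linear functional vanishing on $p(S)$.
Append the coordinate that equals $\lambda(p_v)$ on one component of $G-S$ and $0$ elsewhere.
Only the vertices of $S$ contribute to the sum, so~\eqref{eq:lift} fails with $s=1$.
\item If $G$ is bipartite, append the coordinate that equals $\lambda(p_v)$ on one side and $0$ on the other, for any $\lambda\neq0$.
Then the sum is $0$.
\end{itemize}
Our first result is that, asymptotically, violations of~\eqref{eq:lift} are the only obstructions.

\begin{mainthm}\label{thm:rig}
There is an absolute constant $C$ such that every $n$-vertex graph $G$, with $\ell=\ell(G)$, satisfies
\[
  \ell-C\sqrt{\ell\log n}\ \le\ \rig(G)\ \le\ \ell+C\sqrt{\ell}\,\log^{3/2}n+C\sqrt n .
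\]
\end{mainthm}

Thus $\rig(G)=(1+o(1))\ell(G)$ whenever either side is much larger than $\sqrt n$.
The term $\sqrt n$ is needed:
the graph $K_{n/2,n/2}$ has $\ell=0$, but it is rigid up to dimension $(1+o(1))\sqrt{2n}$~\cite{BR80,Whi84}.
This term disappears in the closely related problem of low-rank matrix completion~\cite{SC10,JJT14}.
Let $\comp(G)$ be the largest $d$ for which a generic Gram matrix of rank $d$
is determined, up to finitely many possibilities, by its entries on the edges of $G$.

\begin{mainthm}\label{thm:comp}
There is an absolute constant $C$ such that every $n$-vertex graph $G$, with $\ell=\ell(G)$, satisfies
\[
  \ell-C\sqrt{\ell\log n}\ \le\ \comp(G)\ \le\ \ell+C\sqrt{\ell}\,\log^{3/2}n+C\log^3n .
\]
\end{mainthm}

For rectangular matrices we obtain a sharper statement (Corollary~\ref{cor:rect}).
Lifts also determine the rank of the rigidity matrix, with no assumption on the density of the graph.

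\begin{mainthm}\label{thm:rank}
For every $n$-vertex graph $G$ and every $1\le d\le n$,
\[
  \left|\,r_d(G)-\frac12\min_q\Bigl\{d(n-d-s)+\sum_{v\in V}\rk_q(N(v))\Bigr\}\right|\ \le\ 8n\sqrt d ,
\]
where $q:V\to\RR^{d+s}$ ranges over all lifts of a generic $p:V\to\RR^d$.
The same estimate holds for the rank of $G$ in the symmetric completion matroid and in Kalai's hyperconnectivity matroid.
\end{mainthm}

The lifting condition refers to a generic configuration, so one may wonder whether it is any easier to check than rigidity.
It is.
Computing $r_d(G)$ deterministically is an instance of Edmonds' problem on symbolic matrices,
for which the approximation scheme of Bl\"aser, Jindal and Pandey~\cite{BJP}
gives an error of $\varepsilon dn$ in time $n^{O(1/\varepsilon)}$.
In contrast, \eqref{eq:lift} has the shape of Hall's condition, and this leads to the following result.

\begin{mainthm}\label{thm:alg}
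There is a deterministic polynomial-time algorithm that, given an $n$-vertex graph $G$, returns an integer $\ell^*$ with
$\ell^*-11\sqrt{\ell^*\log n}\le\ell(G)\le\ell^*$.
In particular, $|\rig(G)-\ell^*|=O(\sqrt n\log^{3/2}n)$.
\end{mainthm}

Our last two results do not mention lifts.
The first shows that the rank in dimension $d$ can be read off from a random sample in a bounded dimension.
The \defn{double cover} $G\times K_2$ is the bipartite graph on two copies of $V$
in which $u$ in one copy is adjacent to $v$ in the other whenever $uv\in E$.

\begin{mainthm}\label{thm:sample}
Let $G$ be an $n$-vertex graph and let $1\le k\le d\le n$.
Let $H$ be the subgraph of $G\times K_2$ induced by keeping each vertex independently with probability $k/d$. Then
\[
  \left|\,r_d(G)-\frac{d^2}{2k^2}\,\E\, r_k(H)\right|\ \le\ \frac{12\,dn}{\sqrt k}.
\]
\end{mainthm}

When $d$ is linear in $n$ and $k$ is fixed, the sample has bounded expected size.
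Rigidity in linear dimension is therefore a matter of graph limits (see~\cite{Lov12} for background).

\begin{mainthm}\label{thm:limit}
For every graphon $W$ there are a function $\rho_W:(0,1)\to\RR$ and a number $\theta_W\in[0,1]$ with the following property.
If a sequence of graphs $G_i$ on $n_i\to\infty$ vertices converges to $W$, then
$r_{\lfloor\theta n_i\rfloor}(G_i)/n_i^2\to\rho_W(\theta)$ for every $\theta\in(0,1)$.
If in addition $\delta(G_i)/n_i\to\alpha$, then
\[
  \rig(G_i)/n_i\ \to\ \min\{\alpha,\theta_W\}.
\]
\end{mainthm}

The proofs let the graph and the dimension grow together.
We keep each vertex with probability $t$ and let $t$ increase from $0$ to $1$.
At each time the motions of the sample give rise to a lift, with $y$ new coordinates say.
One more dimension creates at most about $y$ degrees of freedom.
If the lifting condition holds in dimension $A$, the arriving vertices remove degrees of freedom at rate at least about $Ay$.
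Comparing the two effects eliminates $y$ and leaves a linear differential inequality, which we solve with a random walk.
We run this argument twice, first for rectangular and then for symmetric matrices.

Several ingredients have antecedents.
Adding vertices in a random order goes back to Vill\'anyi~\cite{Vil},
and Peled~\cite{Pel} estimates the rigidity rank of random graphs from local information.
Shared stress kernels come from the theory of global rigidity~\cite{Con05,GHT10},
and lifts in which all neighbourhoods stay flat appear in~\cite{GGLT13}.
Lemma~\ref{lem:growth} adapts the stationarity arguments used for secant varieties~\cite{Ad87,BC23}.
Formulas of the same shape as the one in Section~\ref{sec:rect} are known
for large multiples of a dimension vector of a quiver~\cite{CB96} and for local properties of random linear codes~\cite{LMS}.
What we need, and prove, is an estimate that stays effective when the ambient dimension is far larger than $d$.
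Our algorithm uses the subspace designs of Guruswami and Kopparty~\cite{GK16},
which Brakensiek, Chen, Dhar and Zhang~\cite{BCDZ} first connected with matrix completion matroids.

Section~\ref{sec:prelims} collects the tools.
Section~\ref{sec:rect} deals with rectangular matrices.
Theorems~\ref{thm:rig}--\ref{thm:rank} are proved in Section~\ref{sec:sym},
and Theorems~\ref{thm:alg}--\ref{thm:limit} in Section~\ref{sec:apps}.

\paragraph{Notation}
We write $N(v)$ for the set of neighbours of $v$, not including $v$, and $\delta(G)$ for the minimum degree.
A configuration $p:V\to\RR^d$ is identified with the matrix $P\in\RR^{V\times d}$ whose rows are the $p_v$,
and $\col(P)\subseteq\RR^V$ is its column space.
For a subspace $K\subseteq\RR^V$ and $U\subseteq V$, we let $K|_U$ be the image of $K$ under restriction to $U$.
The standard basis vectors of $\RR^V$ are denoted by $e_v$.
Generic matrices that appear together are assumed to be jointly generic unless we say otherwise.
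We abbreviate $S\cup\{u\}$ and $S\setminus\{u\}$ to $S+u$ and $S-u$, and we put $x^+=\max\{x,0\}$.
Logarithms are natural.

\section{Preliminaries}\label{sec:prelims}

\subsection{Completion ranks}

Let $P\in\RR^{V\times d}$ be generic, and fix a sign.
A \defn{flex} is a matrix $f\in\RR^{V\times d}$ such that $fP^\T\pm Pf^\T$ vanishes on the edges, that is,
\begin{equation}\label{eq:flex}
  \ip{f_u}{p_v}\pm\ip{f_v}{p_u}=0\qquad(uv\in E).
\end{equation}
Let $r^\pm_d(G)$ be the rank of this system.
The sign $+$ gives the symmetric completion matroid~\cite{SC10,JJT14},
and the sign $-$ gives the hyperconnectivity matroid~\cite{Kal85}.

For $d\le n$, let $\dof_d^\pm=\dof_d^\pm(G)$ be the dimension of the space of matrices $fP^\T\pm Pf^\T$ with $f$ a flex.
It is nondecreasing in $d$.
The kernel of $f\mapsto fP^\T\pm Pf^\T$ is $\{PM:M^\T=\mp M\}$, so
\begin{equation}\label{eq:dof}
  \dof_d^+=dn-\binom d2-r_d^+(G),\qquad \dof_d^-=dn-\binom{d+1}2-r_d^-(G).
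\end{equation}
In these terms, $\comp(G)$ is the largest $d$ with $\dof^+_d=0$.
A vertex of degree less than $d$ can be moved on its own, so $\comp(G)$ and $\rig(G)$ are at most $\delta(G)$.

\begin{lemma}\label{lem:loops}
For every $d\ge1$ we have $r_d^+(G)-n\le r_{d-1}(G)\le r_d^+(G)$, and hence $|r_d(G)-r_d^+(G)|\le n$.
For $2\le d\le n$, if $\dof^+_d=0$ then $G$ is $(d-1)$-rigid, and if $G$ is $(d-1)$-rigid then $\dof_d^+\le n$.
\end{lemma}

\begin{proof}
Add the $n$ equations $\ip{f_v}{p_v}=0$ to~\eqref{eq:flex}.
Rescaling the rows of $P$ changes no ranks, so we may take $p_v=(1,p'_v)$ with $p'$ generic.
Write $f_v=(c_v,m_v)$.
The new equations say that $c_v=-\ip{m_v}{p'_v}$, and~\eqref{eq:flex} then becomes $\ip{p'_u-p'_v}{m_u-m_v}=0$.
So the enlarged system has rank $r_{d-1}(G)+n$, which lies between $r_d^+(G)$ and $r_d^+(G)+n$.
The remaining assertions follow from $0\le r_d(G)-r_{d-1}(G)\le n$ and~\eqref{eq:dof}.
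\end{proof}

\subsection{Generic ranks}\label{sec:generic}

The coordinate functions of a lift $q$ span a subspace $K\supseteq\col(P)$ of dimension $d+s$, and $\rk_q(U)=\dim K|_U$.
Every such subspace arises in this way. Define the \defn{deficiency}
\begin{equation}\label{eq:def}
  \Delta_d(G)=\max_{K\supseteq\col(P)}\Bigl\{d(\dim K-d)-\sum_{v\in V}\bigl(\dim K|_{N(v)}-d\bigr)\Bigr\}.
\end{equation}
The choice $K=\col(P)$ shows that $\Delta_d(G)\ge0$, and the lifting condition says that $\Delta_d(G)=0$.
The expression in braces is supermodular in $K$, so over $\mathbb{C}$ it has a unique largest maximiser.
This maximiser is fixed by every automorphism of $\mathbb{C}$ that fixes the entries of $P$,
so it is defined over the field that they generate.
It follows that the maximum is the same over $\RR$ and over $\mathbb{C}$, and the same for all generic $P$.

We will use the following standard fact three times.

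\begin{lemma}\label{lem:maxrank}
Let $L(x)$ be a matrix that depends linearly on a real vector $x$, and suppose that its rank is largest at $x=x_0$.
Then $L(x)(\ker L(x_0))\subseteq\im L(x_0)$ for every $x$.
\end{lemma}

\begin{proof}
Choose $z_1,\dots,z_r$ whose images under $L(x_0)$ form a basis of $\im L(x_0)$.
Suppose that $z\in\ker L(x_0)$ and $L(x)z\notin\im L(x_0)$.
For small $\varepsilon\ne0$, the vectors $L(x_0+\varepsilon x)z_i$ and $L(x_0+\varepsilon x)z=\varepsilon L(x)z$
are linearly independent. This contradicts maximality.
\end{proof}

\subsection{A differential inequality}

For a finite set $R$, let $R_t$ be the random subset that contains each element independently with probability $t$.
For any function $F$ on the subsets of $R$, differentiation gives
\begin{equation}\label{eq:russo}
  \frac{d}{dt}\,\E F(R_t)=\sum_{u\in R}\E\bigl[F(R_t+u)-F(R_t-u)\bigr].
\end{equation}

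Given $A>0$, let $(\Xi_t)_{t\ge0}$ be the compound Poisson process that starts at $0$ and jumps at rate $A/2$,
each jump being a copy of the variable $\Gamma$ with $\pr(\Gamma=j)=2^{-j}$ for $j\ge1$.
Since $\E\Gamma=2$ and $\E\Gamma^2=6$, the variable $\Xi_t$ has mean $At$ and variance $3At$. Hence
\begin{equation}\label{eq:mean}
  \E(At-\Xi_t)^+\le\sqrt{At}.
\end{equation}
For $\theta\ge0$ we have $\E e^{-\theta\Xi_1}\le\exp(-A\theta+\frac32A\theta^2)$,
so $\pr(\Xi_1\le A-x)\le e^{-x^2/(6A)}$ for $x\ge0$.
Integrating gives $\E(A-x-\Xi_1)^+\le3\sqrt A\,e^{-x^2/(6A)}$.
Taking $x=7\sqrt{A\log n}$, we find that for $n\ge2$ and $1\le A\le n$,
\begin{equation}\label{eq:tail}
  2n^3\,\E(a+1-\Xi_1)^+<1\qquad\text{whenever}\qquad a\le A-9\sqrt{A\log n}.
\end{equation}

\begin{lemma}\label{lem:transport}
For $1\le a\le d$, let $c_a,y_a,\eta_a$ be continuously differentiable real functions on $[0,T]$,
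and let all three be zero for $a\le0$. Put $h_a=c_a+y_a$. Suppose that for $1\le a\le d$,
\[
  c_a\le c_{a-1}+y_a\qquad\text{and}\qquad h_a'\le-Ay_a+\eta_a .
\]
Then
\[
  h_d(T)\le\E\,h_{d-\Xi_T}(0)+\int_0^T\E\,\eta_{d-\Xi_{T-t}}(t)\,dt .
\]
\end{lemma}

\begin{proof}
The first hypothesis gives $y_a\ge\frac12(h_a-h_{a-1})+\frac12y_{a-1}$. Iterating,
\[
  y_a\ge\sum_{j\ge0}2^{-j-1}(h_{a-j}-h_{a-j-1})=\tfrac12\bigl(h_a-\E h_{a-\Gamma}\bigr).
\]
Therefore $h_a'-\frac A2(\E h_{a-\Gamma}-h_a)\le\eta_a$, and this also holds trivially for $a\le0$.
The derivative of $t\mapsto\E\,h_{d-\Xi_{T-t}}(t)$ is the expectation of the left-hand side at $a=d-\Xi_{T-t}$.
Integrate from $0$ to $T$.
\end{proof}

\section{Rectangular matrices}\label{sec:rect}

Let $H$ be a bipartite graph with sides $R$ and $C$, and let $P\in\RR^{R\times a}$ and $Q\in\RR^{C\times b}$.
Let $\cN$ be the space of pairs $(f,g)\in\RR^{R\times b}\times\RR^{C\times a}$ such that
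\begin{equation}\label{eq:bi}
  \ip{f_u}{q_v}+\ip{p_u}{g_v}=0\qquad(u\in R,\ v\in C,\ uv\in E(H)),
\end{equation}
and put $D(H,P,Q)=\dim\cN-ab$.
This is the system of bipartite rigidity~\cite{KNN16}. The two sides play symmetric roles in it.
When we pass to an induced subgraph of $H$, we restrict $P$ and $Q$ without changing the notation.
For $A>0$ define
\[
  \Delta_A(H,Q)=\max_{\col(Q)\subseteq K\subseteq\RR^C}
  \Bigl\{A(\dim K-b)-\sum_{u\in R}\bigl(\dim K|_{N(u)}-b\bigr)\Bigr\}.
\]
Thus $\Delta_d(G)=\Delta_d(G\times K_2,Q)$ for generic $Q\in\RR^{V\times d}$.

\begin{lemma}\label{lem:easy}
For all $P$ and $Q$, we have $D(H,P,Q)\ge\Delta_a(H,Q)$.
\end{lemma}

\begin{proof}
Let $K\supseteq\col(Q)$.
The pairs $(f,g)$ with $\col(g)\subseteq K$ form a space of dimension $b|R|+a\dim K$.
For such a pair and for $u\in R$, the vector $Qf_u+gp_u$ lies in $K$.
So its vanishing on $N(u)$ amounts to at most $\dim K|_{N(u)}$ linear conditions.
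\end{proof}

The next proposition is an approximate converse. It places no genericity assumption on $Q$.

\begin{proposition}\label{prop:rect}
Suppose that the entries of $P$ are algebraically independent over those of $Q$.
Let $A>0$ and $0\le t\le1$, and let $H_t=H[R_t\cup C]$. If $\rank Q=b$ or $a=tA$, then
\[
  \E\,D(H_t,P,Q)\le t\,\Delta_A(H,Q)+2|C|\,\E(a-\Xi_t)^+ .
\]
\end{proposition}

\begin{proof}
Let $Z=\RR^C/\col(Q)$, and let $Z_u\subseteq Z$ be the image of the space of vectors that vanish on $N(u)$.
For a subspace $Y\subseteq Z$, put $\psi_u(Y)=\dim\bigl((Y+Z_u)/Z_u\bigr)$.
If $Y=K/\col(Q)$, then $\psi_u(Y)=\dim K|_{N(u)}-\dim\col(Q)|_{N(u)}$.
Writing $w=b-\rank Q$ and $w_u=b-\dim\col(Q)|_{N(u)}$, we get
\begin{equation}\label{eq:eta}
  \Delta_A(H,Q)=\eta-Aw+\sum_{u\in R}w_u,
  \quad\text{where}\quad
  \eta=\max_{Y\subseteq Z}\Bigl\{A\dim Y-\sum_{u\in R}\psi_u(Y)\Bigr\}\ge0 .
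\end{equation}

For $i\le a$, let $p_u^i\in\RR^i$ consist of the first $i$ coordinates of $p_u$.
For $S\subseteq R$, let $\cG_i(S)$ be the space of linear maps $\gamma:\RR^i\to Z$ with $\gamma(p_u^i)\in Z_u$ for all $u\in S$.
Let $Y_i(S)$ be the sum of the images of these maps, and put
\[
  c_i(S)=\dim\cG_i(S),\qquad y_i(S)=\dim Y_i(S),\qquad h_i=c_i+y_i .
\]
A matrix $g$ extends to a solution of~\eqref{eq:bi} on $H[S\cup C]$ exactly when it induces an element of $\cG_a(S)$.
In that case each $f_u$ ranges over an affine space of dimension $w_u$. Hence
\begin{equation}\label{eq:Dc}
  D(H[S\cup C],P,Q)=c_a(S)-aw+\sum_{u\in S}w_u .
\end{equation}

We check the hypotheses of Lemma~\ref{lem:transport}.
Evaluation at the last basis vector of $\RR^i$ maps $\cG_i(S)$ into $Y_i(S)$, and its kernel is a copy of $\cG_{i-1}(S)$.
So $c_i(S)\le c_{i-1}(S)+y_i(S)$.

Next fix $i$, $S$ and $u\in R$, and drop the index $i$.
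For $x\in\RR^i$, let $L(x):\cG(S-u)\to Z/Z_u$ be evaluation at $x$.
Since $p_u$ is generic over the data defining this family, $L(p_u^i)$ has the largest rank in it.
Its kernel is $\cG(S+u)$.
By Lemma~\ref{lem:maxrank}, its image contains the image of $Y(S+u)$ in $Z/Z_u$. Therefore
\[
  c(S-u)-c(S+u)\ \ge\ \psi_u(Y(S+u))\ \ge\ \psi_u(Y(S))-\bigl(y(S-u)-y(S+u)\bigr),
\]
where we used $Y(S+u)\subseteq Y(S)\subseteq Y(S-u)$.
In other words, $h(S+u)-h(S-u)\le-\psi_u(Y(S))$.
Summing over $u$ and using~\eqref{eq:russo} and the definition of $\eta$, we obtain
\[
  \frac d{dt}\,\E h_i(R_t)\le-A\,\E y_i(R_t)+\eta .
\]
Finally, $h_i(\varnothing)=(i+1)\dim Z\le2i|C|$ for $i\ge1$.
Lemma~\ref{lem:transport} now gives
\[
  \E c_a(R_t)\le\E h_a(R_t)\le2|C|\,\E(a-\Xi_t)^++t\eta .
\]
Since $aw=tAw$ by assumption, the result follows from~\eqref{eq:eta} and~\eqref{eq:Dc}.
\end{proof}

Say that $H$ is \defn{$d$-completable} if $D(H,P,Q)=0$ for generic $P$ and $Q$ with $d$ columns each.
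For $d\le\min\{|R|,|C|\}$, this means that a generic $R\times C$ matrix of rank $d$
is determined up to finitely many possibilities by its entries on $E(H)$.

\begin{corollary}\label{cor:rect}
Let $n=|R|+|C|$, let $1\le d\le\min\{|R|,|C|\}$, and let $Q\in\RR^{C\times d}$ be generic.
If $H$ is $d$-completable, then $\Delta_d(H,Q)=0$.
Conversely, if $\Delta_d(H,Q)=0$, then $H$ is $a$-completable for all $1\le a\le d-9\sqrt{d\log n}$.
\end{corollary}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:easy}.
For the second, Proposition~\ref{prop:rect} with $t=1$ and~\eqref{eq:tail} give $D(H,P,Q)<1$ for generic $P$ with $a$ columns.
When $P$ and $Q$ have full column rank, $D(H,P,Q)$ is the dimension of the space of matrices $fQ^\T+Pg^\T$ that vanish on $E(H)$.
So it equals $0$, and it remains $0$ when columns of $Q$ are deleted.
\end{proof}

\section{Symmetric matrices}\label{sec:sym}

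We now return to an arbitrary $n$-vertex graph $G$. One inequality is immediate.

\begin{lemma}\label{lem:sum}
For $1\le d\le n$, we have $\dof^+_d+\dof^-_d\ge\Delta_d(G)$.
\end{lemma}

\begin{proof}
Take $H=G\times K_2$ and $Q=P$, with $P$ generic.
Adding and subtracting the two equations~\eqref{eq:bi} that come from each edge of $G$,
we see that $(f,g)\in\cN$ exactly when $f+g$ is a flex for the sign $+$ and $f-g$ is a flex for the sign $-$.
By~\eqref{eq:dof}, $D(H,P,P)=\dof_d^++\dof_d^-$. Now apply Lemma~\ref{lem:easy}.
\end{proof}

The rest of this section rests on two statements, each valid for both signs.

\begin{proposition}\label{prop:sym}
For all integers $1\le d\le n$ and $1\le A\le n$,
\[
  \dof_d^\pm\le\tfrac12\Delta_A(G)+2A+2n\,\E(d+1-\Xi_1)^+ .
\]
\end{proposition}

\begin{lemma}\label{lem:growth}
Let $d\ge1$ and $j\ge8$, and suppose that $\delta(G)\ge d+j$.
If $\dof_d^\pm>0$, then $\dof^\pm_{d+j}\ge j^2/8$.
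\end{lemma}

\subsection{Stress kernels}

Fix a sign. Let $P_a$ consist of the first $a$ columns of one generic matrix with rows indexed by $V$.
For $S\subseteq V$, an \defn{$a$-stress} on $S$ is an $S\times S$ matrix $\Omega=\pm\Omega^\T$
that is supported on the edges of $G[S]$ and satisfies $\Omega P_a=0$, with $P_a$ restricted to $S$.
The $a$-stresses are the linear dependencies among the equations~\eqref{eq:flex} for $G[S]$.
They therefore form a space of dimension $|E(G[S])|-\varrho_a(S)$, where $\varrho_a(S)=r_a^\pm(G[S])$.

Let $K_a(S)\subseteq\RR^S$ be the common kernel of the $a$-stresses on $S$, and let $\kappa_a(S)$ be its dimension.
Then $K_a(S)$ contains the columns of $P_a$.
The columns of the $a$-stresses span its orthogonal complement, which has dimension $|S|-\kappa_a(S)$.

\begin{lemma}\label{lem:kernel}
Let $S\subseteq V$, $u\in V$ and $a\ge1$, and put $N=N(u)\cap S$.
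\begin{enumerate}
\item[(a)] $|S|-\kappa_a(S)\le\varrho_a(S)-\varrho_{a-1}(S)\le|S|-\kappa_{a-1}(S)$.
\item[(b)] The columns of every flex of $G[S]$ in dimension $a$ lie in $K_a(S)$.
\item[(c)] $\bigl(\varrho_a(S+u)-\varrho_a(S-u)\bigr)-\bigl(\kappa_a(S+u)-\kappa_a(S-u)\bigr)\ge\min\{\dim K_a(S)|_N,\ |N|-1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $x\in\RR^S$, let $L(x)$ send an $(a-1)$-stress $\Omega$ to $\Omega x$.
Let $\xi$ be the last column of $P_a$.
The kernel of $L(\xi)$ is the space of $a$-stresses, so $L(\xi)$ has rank $\varrho_a(S)-\varrho_{a-1}(S)$.
Its image lies in the span of the columns of the $(a-1)$-stresses.
By Lemma~\ref{lem:maxrank}, it contains the columns of all the $a$-stresses.

(b) The system~\eqref{eq:flex} depends linearly on $P$.
By Lemma~\ref{lem:maxrank}, for every flex $f$ and every $X\in\RR^{S\times a}$,
the matrix $fX^\T\pm Xf^\T$ agrees on the edges with a matrix of the form $f'P_a^\T\pm P_af'^\T$.
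It is therefore orthogonal to every $a$-stress $\Omega$.
This says that $\operatorname{tr}(X^\T\Omega f)=0$ for all $X$, so $\Omega f=0$.

(c) Suppose first that row $u$ of every $a$-stress on $S+u$ is zero.
Then the two brackets equal $|N|$ and $1$, and we are done.

Otherwise $e_u\notin K_a(S+u)$, so restriction embeds $K_a(S+u)$ in $K_a(S-u)$,
with codimension $\kappa_a(S-u)-\kappa_a(S+u)$.
Row $u$ of a stress on $S+u$ is supported on $N$ and is orthogonal to $K_a(S+u)$,
and it vanishes exactly for the stresses on $S-u$. Hence
\[
  \varrho_a(S+u)-\varrho_a(S-u)\ge\dim K_a(S+u)|_N\ge\dim K_a(S-u)|_N-\bigl(\kappa_a(S-u)-\kappa_a(S+u)\bigr).
\]
Since $S$ is one of $S+u$ and $S-u$, we have $\dim K_a(S-u)|_N\ge\dim K_a(S)|_N$.
\end{proof}

\subsection{Bounding the degrees of freedom}

\begin{proof}[Proof of Proposition~\ref{prop:sym}]
For $a\ge1$ and $S\subseteq V$, put
\[
  c_a(S)=a|S|-\binom a2-\varrho_a(S),\qquad y_a(S)=\kappa_a(S)-a+1,\qquad h_a=c_a+y_a .
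\]
These numbers may be negative when $S$ is small, which does no harm.
With $c_0=0$, Lemma~\ref{lem:kernel}(a) gives $c_a(S)\le c_{a-1}(S)+y_a(S)$.

Let $K'$ be the span of $K_a(S)$ and the last column of $P_{a+1}$, restricted to $S$.
For $u\in V$ and $N=N(u)\cap S$, we have $\dim K'|_N\le\min\{\dim K_a(S)|_N+1,\ |N|\}$.
So Lemma~\ref{lem:kernel}(c) gives
\begin{equation}\label{eq:step}
  h_a(S+u)-h_a(S-u)\le a+1-\dim K'|_{N(u)\cap S}.
\end{equation}

Let $H_S$ be the subgraph of $G\times K_2$ induced by the whole first copy of $V$ and the set $S$ in the second copy.
Let $P'\in\RR^{V\times A}$ be a new generic matrix, and put $D_a(S)=D(H_S,P',P_{a+1})$.
The space $K'$ contains the columns of $P_{a+1}$, and $\dim K'-(a+1)\ge y_a(S)-2$.
By Lemma~\ref{lem:easy},
\begin{equation}\label{eq:hall}
  \sum_{u\in V}\bigl(a+1-\dim K'|_{N(u)\cap S}\bigr)\le D_a(S)-A\bigl(y_a(S)-2\bigr).
\end{equation}
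Now apply Proposition~\ref{prop:rect} to $G\times K_2$ with the two sides exchanged,
so that $P'$ is the fixed matrix and the second copy of $V$ is sampled. As $\rank P'=A$, this gives
\begin{equation}\label{eq:cols}
  \E D_a(V_t)\le t\,\Delta_A(G)+2n\,\E(a+1-\Xi_t)^+ .
\end{equation}
Combining~\eqref{eq:russo} with~\eqref{eq:step}--\eqref{eq:cols}, we obtain
\[
  \frac d{dt}\,\E h_a(V_t)\le-A\,\E y_a(V_t)+\eta_a(t),\qquad
  \eta_a(t)=t\,\Delta_A(G)+2A+2n\,\E(a+1-\Xi_t)^+ .
\]
We have $h_a(\varnothing)\le0$ for all $a\ge1$.
Moreover, the sum of independent copies of $\Xi_t$ and $\Xi_{1-t}$ is distributed as $\Xi_1$.
Hence Lemma~\ref{lem:transport} with $T=1$ yields
\[
  h_d(V)\le\int_0^1\bigl(t\,\Delta_A(G)+2A+2n\,\E(d+1-\Xi_1)^+\bigr)\,dt .
\]
Finally, $\dof_d^\pm\le c_d(V)\le h_d(V)$, by~\eqref{eq:dof} and since $\kappa_d(V)\ge d$.
\end{proof}

\subsection{From one flex to many}

In this subsection we write $K_a=K_a(V)$ and $\kappa_a=\kappa_a(V)$. Note that $\kappa_a$ is nondecreasing in $a$.

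\begin{claim}\label{claim:jump}
If $a\ge1$ and $a<\kappa_a<\delta(G)$, then $\kappa_{a+1}\ge\kappa_a+2$.
\end{claim}

\begin{proof}
Write $P=P_a$ and $K=K_a$. We first show that $K$ contains no $e_v$.
If $e_v\in K$, then no stress uses an edge at $v$, so $K=K_a(V-v)\oplus\RR e_v$.
Also, for each $w\in N(v)$ there is a matrix $f$ such that $X=fP^\T\pm Pf^\T$
is nonzero on $vw$ and zero on all other edges.
The restriction of $f$ to $V-v$ is a flex of $G-v$, so $\col(f)\subseteq K$ by Lemma~\ref{lem:kernel}(b).
Hence row $v$ of $X$ lies in $K$.
Letting $w$ vary gives $\dim K|_{N(v)}=|N(v)|\ge\delta(G)$, a contradiction.

For a matrix $X$ near $P$, let $K(X)$ be the common kernel of the stresses defined with $X$ in place of $P$.
As $P$ is generic, $K(X)$ has constant dimension and depends smoothly on $X$ near $P$.
For $h\in K$ and a direction $\dot P$, choose a smooth section $h(X)\in K(X)$ with $h(P)=h$.
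Let $\nabla_{\dot P}h\in\RR^V/K$ be the class of its derivative in the direction $\dot P$.
This class does not depend on the section, and it is bilinear in $(\dot P,h)$.

Suppose that $\kappa_{a+1}\le\kappa_a+1$.
Then for every $\xi\in\RR^V$ that is generic over $P$, the stress kernel of the matrix $(P,\xi)$ equals $K+\RR\xi$.
Every stress for $(P,\xi)$ is a stress for $P+\varepsilon\xi\lambda^\T$, where $\lambda\in\RR^a$ is arbitrary.
So $K(P+\varepsilon\xi\lambda^\T)\subseteq K+\RR\xi$,
and $\nabla_{\xi\lambda^\T}h$ is a multiple of the class $\bar\xi\in\RR^V/K$.
By continuity, $\nabla_{\xi\lambda^\T}h$ and $\bar\xi$ are linearly dependent for all $\xi$.
Both are linear in $\xi$, and $\dim(\RR^V/K)\ge2$ because $\kappa_a<\delta(G)<n$. It follows that
\[
  \nabla_{\xi\lambda^\T}h=\mu(\lambda,h)\,\bar\xi
\]
for some bilinear form $\mu$ on $\RR^a\times K$.
Since $\dim K>a$, there is a nonzero $h\in K$ with $\mu(\cdot,h)=0$.

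Choose $v$ with $h_v\ne0$.
Multiplying row $v$ of $P$ by $1+\varepsilon$ multiplies coordinate $v$ of the stress kernel by $1+\varepsilon$.
Therefore $0=\nabla_{e_vp_v^\T}h=h_v\bar e_v$. This means that $e_v\in K$, which we have ruled out.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Suppose that $\kappa_d=d$.
By Lemma~\ref{lem:kernel}(b), the matrix $fP_d^\T\pm P_df^\T$ of any flex then has the form $P_dMP_d^\T$.
Its row $u$ vanishes on at least $d$ neighbours of $u$, whose vectors span $\RR^d$, so the whole row vanishes.
This contradicts $\dof^\pm_d>0$.

Hence $\kappa_d\ge d+1$.
By Claim~\ref{claim:jump} and induction, $\kappa_{d+i}\ge\min\{d+1+2i,\ d+j\}$ for $0\le i\le j$.
By~\eqref{eq:dof} and Lemma~\ref{lem:kernel}(a), we have $\dof^\pm_{a+1}-\dof^\pm_a\ge\kappa_a-a-1$. Thus
\[
  \dof^\pm_{d+j}\ge\sum_{i=0}^{j-1}\bigl(\min\{i+1,\ j-i\}-1\bigr)\ge\frac{j^2}4-j\ge\frac{j^2}8 .\qedhere
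\]
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Proposition~\ref{prop:sym} with $A=d$, together with~\eqref{eq:mean}, gives
$\dof_d^\pm\le\frac12\Delta_d(G)+6n\sqrt d$ for both signs.
Combining this with Lemma~\ref{lem:sum}, we get $|\dof^\pm_d-\frac12\Delta_d(G)|\le6n\sqrt d$.
By~\eqref{eq:def}, the minimum in the theorem equals $2dn-d^2-\Delta_d(G)$.
By~\eqref{eq:dof}, $r_d^\pm(G)$ differs from half of this minimum by at most $6n\sqrt d+d/2$.
By Lemma~\ref{lem:loops}, passing to $r_d(G)$ adds at most $n$ to the error.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:rig} and~\ref{thm:comp}]
We begin with the lower bounds.
We may assume that $\ell\ge1$, so that $\Delta_\ell(G)=0$ and $\delta(G)\ge\ell$. Put
\[
  d=\lfloor\ell-9\sqrt{\ell\log n}\rfloor,\qquad j=\lceil8\sqrt\ell\,\rceil .
\]
If $d-j\le1$, the bounds are trivial for a suitable $C$.
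Otherwise Proposition~\ref{prop:sym} with $A=\ell$ and~\eqref{eq:tail} give $\dof_d^+\le2\ell+1<j^2/8$.
So $\dof^+_{d-j}=0$ by Lemma~\ref{lem:growth}.
Thus $\comp(G)\ge d-j$, and $\rig(G)\ge d-j-1$ by Lemma~\ref{lem:loops}.

For the upper bounds, let $(d,B)$ be either $(\rig(G),n)$ or $(\comp(G),0)$, and assume that $d\ge1$.
In both cases $\delta(G)\ge d$, and $\dof_a^+\le B$ for all $a\le d$. Put
\[
  L=\lceil9\sqrt{d\log n}\,\rceil,\qquad m=\lceil2\log_2n\rceil,\qquad j=\lceil8\sqrt{B+d}\,\rceil .
\]
We claim that $\ell\ge d-mL-j$. We may assume that the right-hand side is positive.
For $L<A\le d$, Proposition~\ref{prop:sym}, inequality~\eqref{eq:tail} and Lemma~\ref{lem:sum} give
\[
  \dof^-_{A-L}\le\tfrac12\Delta_A(G)+2A+1\le\tfrac12\dof^-_A+\tfrac12B+3d .
\]
Applying this $m$ times, starting from $\dof^-_d\le n^2$, we get $\dof^-_{d-mL}\le B+7d$.
So both $\dof^+_{d-mL}$ and $\dof^-_{d-mL}$ are smaller than $j^2/8$.
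By Lemma~\ref{lem:growth}, both $\dof^+$ and $\dof^-$ vanish in dimension $d-mL-j$.
By Lemma~\ref{lem:sum}, the lifting condition holds in that dimension. This proves the claim.

We have shown that $d\le\ell+O(\sqrt d\log^{3/2}n+\sqrt B)$.
Solving this quadratic inequality in $\sqrt d$ gives
$d\le\ell+O(\sqrt\ell\log^{3/2}n+\log^3n+\sqrt B)$, as required.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{A deterministic algorithm}

We replace the generic configuration by an explicit one, and then apply the following result on noncommutative rank.

\begin{theorem}[\cite{GGOW,IQS}]\label{thm:nc}
Given rational matrices $M_1,\dots,M_r$ of the same size, one can decide in deterministic polynomial time
whether there is a subspace $U$ with $\dim(M_1U+\dots+M_rU)<\dim U$.
The answer is the same for rational and for real subspaces.
\end{theorem}

Let $V=\{1,\dots,n\}$ and $m=n^2$.
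Let $\hat H$ be the bipartite graph with sides $R=V$ and $C=V\times\{0,\dots,m-1\}$,
in which $u$ is adjacent to $(v,i)$ whenever $uv\in E$.
For $2\le A<n$, identify $\RR^{m(A-1)}$ with the polynomials of degree less than $m(A-1)$.
Let $\hat Q_A$ be the integer matrix whose row $(v,i)$ is the functional $\phi\mapsto\phi^{(i)}(v)$.
It has full column rank, by Hermite interpolation.
We say that $A$ \defn{passes} if $\Delta_A(\hat H,\hat Q_A)=0$.

\begin{lemma}\label{lem:explicit}
Let $2\le A<n$.
If $G$ satisfies the lifting condition in dimension $A$, then $A$ passes.
If $A$ passes, then $G$ satisfies the lifting condition in every dimension $1\le a\le A-9\sqrt{A\log n}$.
\end{lemma}

\begin{proof}
Assume the lifting condition in dimension $A$, and let $P\in\RR^{V\times A}$ be generic.
Let $(f,g)$ solve~\eqref{eq:bi} for $(\hat H,P,\hat Q_A)$.
Each $f_u$ is a polynomial, so we may view $f$ as a polynomial with coefficients in $\RR^V$.
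Let $K$ be the span of these coefficients and $\col(P)$, and suppose that $s=\dim K-A>0$.

Composing $f$ with the linear functionals on $K/\col(P)$ gives an $s$-dimensional space $\Phi$ of polynomials.
For $i<m$, the equations say that $f^{(i)}(v)$ agrees on $N(v)$ with a vector of $\col(P)$.
So $\Phi$ has a subspace of dimension $k_v=\dim K|_{N(v)}-A$ whose members vanish to order at least $m$ at $v$.
The Wronskian of a basis of $\Phi$ is nonzero and has degree at most $sm(A-1)$.
It vanishes to order at least $k_v(m-n)$ at each $v$.
The lifting condition gives $\sum_vk_v\ge As$, so $A(m-n)\le m(A-1)$.
This says that $m\le An$, which is false.

Hence all the coefficients of $f$ lie in $\col(P)$.
As $\delta(G)\ge A$, the matrix $g$ is determined by $f$.
So $\dim\cN\le Am(A-1)$, that is, $D(\hat H,P,\hat Q_A)\le0$. By Lemma~\ref{lem:easy}, $A$ passes.

Conversely, suppose that $A$ passes, and let $P\in\RR^{V\times a}$ be generic.
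Since $|C|=n^3$, Proposition~\ref{prop:rect} with $t=1$ and~\eqref{eq:tail} give $D(\hat H,P,\hat Q_A)\le0$.
Apply Lemma~\ref{lem:easy} with the sides exchanged. For every $K\supseteq\col(P)$ we get
\[
  m(A-1)(\dim K-a)\le m\sum_{v\in V}\bigl(\dim K|_{N(v)}-a\bigr).
\]
As $a\le A-1$, this implies the lifting condition in dimension $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We use the notation of the proof of Proposition~\ref{prop:rect}.
By~\eqref{eq:eta}, $A$ passes exactly when $\eta=0$ and all the $w_u$ are $0$.
The latter condition is a rank computation.
For the former, let $M_{u,i}:Z^A\to\bigoplus_{v\in V}Z/Z_v$ send $(z_1,\dots,z_A)$ to the class of $z_i$ in the summand $Z/Z_u$.
Let $U\subseteq Z^A$ be a subspace, and let $Y$ be the span of all the components of its vectors. Then
\[
  \dim\sum_{u,i}M_{u,i}U=\sum_u\psi_u(Y)\qquad\text{and}\qquad\dim U\le A\dim Y,
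\]
with equality in the second relation when $U=Y^A$.
So Theorem~\ref{thm:nc} decides whether $\eta=0$. All the matrices involved have polynomial bit size.

The algorithm returns the largest $A$ that passes, or $1$ if there is none.
The bounds on $\ell(G)$ follow from Lemma~\ref{lem:explicit}, and the last assertion from Theorem~\ref{thm:rig}.
\end{proof}

\subsection{Sampling and graph limits}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Put $t=k/d$.
For a bipartite graph $F$ with sides $R$ and $C$, write $D_{a,b}(F)=D(F,P,Q)$,
where $P$ and $Q$ are generic with $a$ and $b$ columns. We claim that
\begin{equation}\label{eq:sand}
  t\,\Delta_d(F,Q)\le\E D_{k,b}(F[R_t\cup C])\le t\,\Delta_d(F,Q)+2|C|\sqrt k .
\end{equation}
For the lower bound, apply Lemma~\ref{lem:easy} to the sample, using the subspace that attains $\Delta_d(F,Q)$.
The upper bound follows from Proposition~\ref{prop:rect} with $A=d$ and from~\eqref{eq:mean}.
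Comparing~\eqref{eq:sand} with its special case $k=d$, and using $t\sqrt d\le\sqrt k$, we get
\[
  \bigl|\E D_{k,b}(F[R_t\cup C])-t\,D_{d,b}(F)\bigr|\le2|C|\sqrt k .
\]
Apply this first to one side of $G\times K_2$ and then, for each outcome, to the other side. The result is
\[
  \bigl|\E D_{k,k}(H)-t^2D_{d,d}(G\times K_2)\bigr|\le4tn\sqrt k .
\]
By~\eqref{eq:sand} with $k=d$, the numbers $D_{d,d}(G\times K_2)$ and $\Delta_d(G)$ differ by at most $2n\sqrt d$. Hence
\[
  \bigl|\Delta_d(G)-t^{-2}\,\E D_{k,k}(H)\bigr|\le6dn/\sqrt k .
\]
For the bipartite graph $H$, the system~\eqref{eq:bi} is the system~\eqref{eq:flex} with the sign $+$.
So $D_{k,k}(H)=k|V(H)|-k^2-r_k^+(H)$, and therefore
\[
  t^{-2}\,\E D_{k,k}(H)=2dn-d^2-t^{-2}\,\E r_k^+(H).
\]
Together with Theorem~\ref{thm:rank}, this shows that $r_d(G)$ differs from $\E r_k^+(H)/(2t^2)$
by at most $3dn/\sqrt k+8n\sqrt d$.
By Lemma~\ref{lem:loops}, replacing $r_k^+(H)$ by $r_k(H)$ adds at most $dn/k$.
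The total is at most $12dn/\sqrt k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Fix $\theta\in(0,1)$ and $k\ge1$.
Let $H_i$ be the sample of Theorem~\ref{thm:sample} for $G_i$ and $d=\lfloor\theta n_i\rfloor$.
The sizes of its two sides converge to independent Poisson variables with mean $k/\theta$.
With probability tending to $1$, no vertex of $G_i$ is chosen on both sides.
Since $G_i\to W$, the graph $H_i$ converges in distribution to a random bipartite graph that depends only on $W$, $\theta$ and $k$.
The variables $r_k(H_i)\le k|V(H_i)|$ are uniformly integrable, so $\E r_k(H_i)$ tends to a limit $\mu_k=\mu_k(W,\theta)$.
By Theorem~\ref{thm:sample}, every limit point of $r_{\lfloor\theta n_i\rfloor}(G_i)/n_i^2$
lies within $12/\sqrt k$ of $\theta^2\mu_k/(2k^2)$.
Letting $k\to\infty$ proves the first assertion.

Let $\theta_W$ be the supremum of the $\theta\in(0,1)$ with $\rho_W(\theta)=\theta-\theta^2/2$, or $0$ if there is none.
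By~\eqref{eq:dof} and Lemma~\ref{lem:loops},
\[
  \dof^+_{\lfloor\theta n_i\rfloor}(G_i)/n_i^2\ \to\ \theta-\theta^2/2-\rho_W(\theta).
\]
By monotonicity, this limit is $0$ for $\theta<\theta_W$ and positive for $\theta>\theta_W$.
In the second case, Lemma~\ref{lem:loops} shows that $\rig(G_i)\le\theta n_i$ for large $i$.
As $\rig(G_i)\le\delta(G_i)$, we get $\limsup\rig(G_i)/n_i\le\min\{\alpha,\theta_W\}$.

Finally, let $0<\theta<\theta'<\min\{\alpha,\theta_W\}$.
Then $\dof^+_{\lfloor\theta'n_i\rfloor}(G_i)=o(n_i^2)$, and $\delta(G_i)\ge\theta'n_i$ for large $i$.
Lemma~\ref{lem:growth} forces $\dof^+_{\lfloor\theta n_i\rfloor}(G_i)=0$ for large $i$.
By Lemma~\ref{lem:loops}, $\liminf\rig(G_i)/n_i\ge\theta$.
\end{proof}

\section{Concluding remarks}

We have shown that lifts of a generic configuration account for the rank of the rigidity matrix of every graph up to $O(n\sqrt d)$,
and for its rigidity whenever the dimension is much larger than $\sqrt n$.
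These results are asymptotic.
They do not give an exact characterisation in any fixed dimension.
Nor do they decide statements that are sensitive to a single unit of degree, such as the exact form of the conjecture in~\cite{KLM}.

Three questions seem natural.
First, can the error in Theorem~\ref{thm:rank} be reduced to $O(n)$?
The factor $\sqrt d$ in our proof comes from the fluctuations of the random sample.
Second, below dimension $\sqrt n$ the lifting condition is still asymptotically sufficient for rigidity, but it is no longer necessary.
The reason is the $n$ additional equations in Lemma~\ref{lem:loops},
and it would be interesting to find a variant of~\eqref{eq:lift} that takes them into account.
Third, can one compute $\theta_W$ for a step function $W$ by an explicit finite formula?

\end{document}
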